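\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\br}{\mathbf R}
\newcommand{\bz}{\mathbf Z}
\newcommand{\bq}{\mathbf Q}
\newcommand{\bn}{\mathbf N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sub}{\operatorname{Sub}}
\newcommand{\wf}{\operatorname{WF}}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\Eu}{\mathfrak D}

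\begin{document}

\title[Solvability is undecidable]{Undecidability of local solvability\\ for operators of subprincipal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether the heat operator with imaginary drift $\partial_t-\Delta_y+VD_x$, where $V$ is a polynomial with rational coefficients, is locally solvable at the origin. The same holds for second order operators with real coefficients, and for operators of subprincipal type that are translation invariant along the leaves of the double characteristic manifold. In each class the problem is $\Sigma^0_2$-complete, already for a one-parameter family of operators whose full symbols satisfy condition~$(\Psi)$. In particular, condition $\sub_2(\Psi)$ is not sufficient for solvability, and no decidable or semialgebraic condition can be added to it to give a characterization.
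\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a differential operator $P$ whose principal symbol $p$ vanishes of second order on an involutive manifold $\Sigma$. We call $P$ locally solvable at a point if the point has an open neighborhood $\Omega$ such that
\begin{equation}
Pu=f
\end{equation}
has a solution $u\in\mathcal D'(\Omega)$ for every $f\in C_0^\infty(\Omega)$.

When $P$ is of principal type, the answer to the solvability problem is the Nirenberg--Treves condition $(\Psi)$: for every smooth $a\ne0$,
\begin{multline}\label{psi}
\text{$\im ap$ never passes from negative to positive values}\\
\text{in the forward direction of a null bicharacteristic of $\re ap$.}
\end{multline}
See \cite{NT} and \cite{BF} for differential operators, and \cite{Ho4}, \cite{De06} and \cite{Le06} for pseudodifferential operators. For polynomial coefficients this condition can be checked by a finite computation, see Example~\ref{exprinc}.

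At double characteristics the lower order terms matter, and one would like to have a condition of the same kind for the refined principal symbol, the sum of the principal and subprincipal symbols. For products of two real symbols, Mendoza and Uhlmann gave a necessary condition in \cite{MU1} and a sufficient one in \cite{MU2}. Evolution operators modeled on Kannai's unsolvable operator $\partial_t+t\partial_y^2$ from \cite{Ka} were studied in \cite{CPT} and \cite{CCP}.

The most systematic approach is due to Dencker \cite{De15}, \cite{De17}. He considered operators of \emph{subprincipal type}, for which a blowup at $\Sigma$ of the refined principal symbol is of principal type. Condition $(\Psi)$ for this blowup is called $\sub_k(\Psi)$, where $k$ is the order of vanishing of $p$. In \cite{De17} it is proved to be necessary for solvability when the blowup is constant on the leaves of $\Sigma$ and its normal derivatives are suitably small. In \cite{De24} a condition of this type is proved to be sufficient when $p$ is real with nondegenerate Hessian, and the real part of the subprincipal symbol is of principal type and constant on the leaves. The question behind these results is which condition characterizes solvability for operators of subprincipal type.

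We shall show that there is no such condition that can be checked, in the precise sense that the problem is algorithmically unsolvable. This happens already for
\begin{equation}\label{heat}
\partial_t-\Delta_y+VD_x ,
\end{equation}
where $V$ is a real polynomial. This operator has the principal symbol $|\eta|^2$ and a subprincipal symbol of principal type. It also happens for second order operators with real coefficients, and within the class of subprincipal type operators of \cite{De17} which are constant on the leaves. In all our examples the full symbol satisfies condition $(\Psi)$. Theorem~\ref{mainthm} determines the exact degree of unsolvability: local solvability is $\Sigma^0_2$-complete. Thus no criterion has a simpler logical form than the a priori estimate to which solvability is equivalent by functional analysis.

The reason is a tunneling effect. After a Fourier transformation in $x$, the operator \eqref{heat} becomes $\partial_t+H(t)$ with $H(t)$ a Schr\"odinger operator, and solvability fails when an eigenvalue of $H(t)$ crosses zero downwards fast enough. Condition $(\Psi)$ only restricts the motion of the potential where it is negative. But an eigenfunction has mass also where the potential is positive, so the eigenvalue may move against the symbol. We construct a perturbed harmonic oscillator for which the direction of the crossing is the sign of a prescribed polynomial in the quantum numbers. The negative solution of Hilbert's tenth problem \cite{Ma} then gives the result.

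The encoding of Diophantine equations by commuting operators with integer spectrum was used by Denef and Lipshitz \cite{DL} to show that the existence of power series solutions of linear equations is undecidable. It easily gives very degenerate operators of high order for which solvability is undecidable, see Example~\ref{exrot}, but it does not apply to \eqref{heat}. Arithmetic conditions for local solvability appear in the work of M\"uller and Ricci \cite{MR} on nilpotent groups. The question whether a local problem of analysis has an algebraic solution goes back to Arnold \cite{Ar}. That condition $(\Psi)$ does not pass from symbols to operators was seen in Lerner's example \cite{Le94}, where it affects the loss of derivatives. Our tools are the reduction to an eigenvalue of Grushin \cite{Gr} and Sj\"ostrand \cite{Sj}, the method of averaging, and the hypervirial relations for oscillators, see \cite{SD}. As far as we know, neither the undecidability for these classes nor the insufficiency of $\sub_2(\Psi)$ has been proved before.

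The paper is organized as follows. The results are stated in Sect.~\ref{state} and illustrated in Sect.~\ref{examples}. We construct the potential in Sect.~\ref{pot} and compute the direction of the level crossings in Sect.~\ref{cross}. The a priori estimates are proved in Sect.~\ref{est}, and the pseudomodes are constructed in Sect.~\ref{modes}. Sect.~\ref{lempf} contains the proof of a lemma used in the estimates, and the theorems are proved in Sect.~\ref{pf}.

\section{Statement of results}\label{state}

We shall use the variables $t,x,z,r\in\br$, $y=(y_0,\dots,y_d)\in\br^{d+1}$ and $s=(s_1,s_2)\in\br^2$. The dual variables of $t,x,z,y$ are $\tau,\xi,\zeta,\eta$, and $D=-i\partial$. For a real polynomial $V(t,y,r,s)$ and an integer $M\ge2$ we put
\begin{align}
P_1&=\partial_t-\Delta_y+VD_x,\label{P1}\\
P_2&=\partial_t-\Delta_y+VD_x^2,\label{P2}\\
P_3&=D_x^{2M}\partial_t+D_x^{2M-2}D_z^2(-\Delta_y+VD_x^2)+D_z^{2M+2}.\label{P3}
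\end{align}
The variable $z$ is omitted for $P_1$ and $P_2$, and there are no derivatives in $r$ and $s$. Let $\Gamma$ be the ray over the origin where $\xi>0$ and all the other dual variables vanish.

Since $V$ is independent of $x$ and $z$, the Weyl symbol of $P_j$ is equal to the standard symbol. For $\xi\ne0$ it is a positive multiple of
\begin{equation}\label{symb}
i\tau+\kappa\,(|\eta|^2+\lambda V+E),
\end{equation}
where for $j=1,2,3$ respectively
\begin{equation}\label{kle}
(\kappa,\lambda,E)=(1,\xi,0),\qquad(1,\xi^2,0),\qquad
\bigl(\zeta^2/\xi^2,\ \xi^2,\ \zeta^{2M}/\xi^{2M-2}\bigr).
\end{equation}

\begin{defn}
We say that $V$ is \emph{admissible} if, near the origin,
\[
V(t_1,y,r,s)V(t_2,y,r,s)\ge V(t_2,y,r,s)^2\qquad\text{when } t_1\le t_2 .
\]
\end{defn}

If $V$ is admissible and $\lambda V(t_2)<0$, then $\lambda V(t_1)\le\lambda V(t_2)$ for $t_1\le t_2$. Since $E\ge0$, the real part of \eqref{symb} cannot change sign from $+$ to $-$ as $t$ increases. This is \eqref{psi} for the symbol \eqref{symb} with $a=-i$, and one factor $a$ suffices by \cite[Theorem~26.4.12]{Ho4}. So the full symbols satisfy condition $(\Psi)$ when $V$ is admissible.

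\begin{rem}\label{geom}
The operator $P_1$ is elliptic outside the involutive manifold $\Sigma=\{\eta=0\}$, where its principal symbol has a constant definite Hessian. The subprincipal symbol $i\tau+V\xi$ has a Hamilton field transversal to the leaves, but it need not be constant on them. The operator $P_2$ has real coefficients.

Near $\Gamma$, the principal symbol of $P_3$ vanishes of second order on the nonradial involutive manifold $\Sigma=\{\zeta=0\}$. Outside $\Sigma$ it is of real principal type, since $\partial_\zeta E\ne0$ there. The reduced subprincipal symbol of \cite[Sect.~2]{De17} is
\[
p_{s,2}=i\tau\xi^{2M}+\zeta^2\xi^{2M-2}(|\eta|^2+V\xi^2).
\]
It is independent of the leaf variable $z$, and $\partial_\tau p_{s,2}\ne0$. Thus $P_3$ is of subprincipal type in the sense of \cite{De17}, and it commutes with translations along the leaves. It satisfies $\sub_2(\Psi)$ when $V$ is admissible. Here the Hessian is degenerate.
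\end{rem}

Following \cite[Sect.~26.4]{Ho4}, we say that $P$ is microlocally solvable at $\Gamma$ if there is an $N$ such that for every $f\in H^{loc}_{(N)}$ one can find a distribution $u$ with $\Gamma\cap\wf(Pu-f)=\emptyset$. This follows from local solvability at the origin by \cite[Theorem~26.4.2]{Ho4}.

Recall that a set $A\subset\bn$ is of class $\Sigma^0_2$ if there is an algorithmically decidable relation $R$ such that
\begin{equation}\label{sigma2}
a\in A\iff\exists\,k\ \forall\,l\ \ R(a,k,l).
\end{equation}
The set is $\Sigma^0_2$-complete if every set of this class reduces to it by a computable map. An example is the set of programs that halt on only finitely many inputs, see \cite{So}. The following is our main result.

\begin{thm}\label{mainthm}
Let $A\subset\bn$ be any set of class $\Sigma^0_2$. Then there are integers $d$ and $M$ and a polynomial $V_a(t,y,r,s)\in\bq[a,t,y,r,s]$, admissible for every $a$, with the following property. For $a\in\bn$ and $j=1,2,3$, the operator $P_j$ with $V=V_a$ is locally solvable at the origin if and only if $a\in A$. The same holds for microlocal solvability at~$\Gamma$.

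Conversely, the differential operators with polynomial coefficients over $\bq(i)$ that are locally solvable at the origin form a set of class $\Sigma^0_2$.
\end{thm}

A $\Sigma^0_2$-complete set and its complement both fail to be recursively enumerable. By taking $A$ complete, we obtain the following consequence.

\begin{cor}
In each of the classes \eqref{P1}--\eqref{P3} with admissible $V$, local solvability at the origin is undecidable, for a fixed dimension, order and degree. No algorithm can list the solvable operators in the class, and none can list the unsolvable ones. In particular, $\sub_2(\Psi)$ is not sufficient for solvability of subprincipal type operators that are constant on the leaves, and no decidable condition added to it gives a necessary and sufficient one.
\end{cor}

Theorem~\ref{mainthm} will be derived from the following exact criterion.

\begin{thm}\label{crit}
Let $F(k,r)$ be a real polynomial in $k\in\br^m$ and $r\in\br$, $m\ge1$. Let $L\ge2$ be an even integer which is at least twice the degree of $F$ in $k$, and put $d=2m$, $M=8L+15$. Then the polynomial $V$ given by \eqref{Vdef} is admissible, and for $j=1,2,3$ the following are equivalent.
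\begin{enumerate}
\item[(i)] There is a $c>0$ such that $F(k,r)\ge0$ for all $k\in\bz^m$ and $|r|<c$.
\item[(ii)] The origin has a neighborhood $\Omega$ such that $P_ju=f$ has a solution $u\in L^2(\Omega)$ for every $f\in L^2(\Omega)$.
\item[(iii)] $P_j$ is locally solvable at the origin.
\item[(iv)] $P_j$ is microlocally solvable at $\Gamma$.
\end{enumerate}
The coefficients of $V$ are explicit polynomials over $\bq$ in the coefficients of $F$.
\end{thm}

These results leave room for criteria which, like (i), involve infinitely many integers. They also leave open the case of a nondegenerate complex Hessian with symbols that are constant on the leaves. We have not tried to minimize the dimension in Theorem~\ref{mainthm}.

To prove nonsolvability we shall use the following estimate, where $\mn{\cdot}_{(\mu)}$ is the $L^2$ Sobolev norm of order $\mu$.

\begin{rem}\label{solvrem}
Let $P$ be microlocally solvable at $\Gamma$ and let $\Omega$ be a bounded neighborhood of the origin. By \cite[Lemma~26.4.5]{Ho4} there are integers $\mu,\nu$ and a properly supported pseudodifferential operator $B$ with $\Gamma\cap\wf(B)=\emptyset$ such that
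\begin{equation}\label{solvest}
\mn u_{(-\mu)}\le C\bigl(\mn{P^*u}_{(\nu)}+\mn u_{(-\mu-1)}+\mn{Bu}_{(0)}\bigr),\qquad u\in C_0^\infty(\Omega).
\end{equation}
\end{rem}

\section{Examples}\label{examples}

\begin{exe}\label{exsmall}
The tunneling effect can be seen already in four variables. Let
\[
P=\partial_t-\partial_y^2+(y^2-s^4)(s^4-ts^2y^2+y^4)D_x,\qquad (t,x,y,s)\in\br^4 .
\]
The second factor is nonnegative and nonincreasing in $t$ for $|t|<2$, so the full symbol satisfies $(\Psi)$. Put $\ve=s^2$, $y=\ve Z$ and $\xi=\ve^{-6}$. Then $P$ becomes $\partial_t+\ve^{-2}h$ with
\[
h=-\partial_Z^2+Z^2-1+\ve t\,Z^2(1-Z^2)+O(\ve^2).
\]
The coefficient of $t$ is nonnegative in the well $|Z|\le1$. But in the ground state $e^{-Z^2/2}$ the mean of $Z^2(1-Z^2)$ is $\frac12-\frac34<0$. Thus the lowest eigenvalue decreases through zero, and $P$ is not solvable at the origin, see Remark~\ref{smallrem}.
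\end{exe}

\begin{exe}
Let $m=1$ and $F=16(k-a)^2-1$ with $a\in\br$. Theorem~\ref{crit} gives operators $P_1$ in eight variables, depending polynomially on $a$, which are solvable precisely when the distance from $a$ to $\bz$ is at least $1/4$. This set has infinitely many components. So solvability is not a semialgebraic condition on the coefficients, and it is not definable in any o-minimal structure. The same is true for $P_2$ and $P_3$.
\end{exe}

\begin{exe}
If $F=2f(k)^2-1$ where $f$ has integer coefficients, then $P_j$ is solvable if and only if $f$ has no integer zero. By \cite{DMR}, one can therefore write down an operator \eqref{heat} whose local solvability is equivalent to the Riemann hypothesis.
\end{exe}

\begin{exe}\label{exprinc}
Solvability is decidable for operators with polynomial coefficients over $\bq(i)$ such that $\partial_\xi p\ne0$ on the characteristics. In fact, by \cite{NT} solvability fails exactly when there are points arbitrarily close to the origin, and constants $a\in\mathbf C$, at which $\re ap=0$, $\partial_\xi\re ap\ne0$, and the first nonvanishing $H_{\re ap}^l\im ap$ has odd $l$. These are polynomials in the variables, the dual variables, $\re a$ and $\im a$. The ideals generated by the first $l$ of them stabilize as soon as two consecutive ones are equal, and equality can be tested. So the condition is a first order statement about real numbers, which is decidable by Tarski's theorem.
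\end{exe}

\begin{exe}\label{exrot}
Let $R_1,\dots,R_m$ be the angular momentum operators in the $m$ coordinate planes of $(\br^2)^m$, and let $f$ have integer coefficients. If $f$ has no integer zero, then $\mn u\le\mn{f(R)u}$, so the symmetric operator $f(R)$ is solvable. Otherwise it annihilates test functions with support arbitrarily close to the origin, so it is not solvable. This is the device of \cite{DL}. The symbol of $f(R)$ is constant over the origin, so the example says nothing about operators of subprincipal type.
\end{exe}

\section{The potential}\label{pot}

We first recall the moments of the harmonic oscillator. Let $\cO=\{1,3,5,\dots\}$. For $\beta>0$, the operator $-\beta^2\partial_Z^2+Z^2$ on $\br$ has the simple eigenvalues $\beta n$, $n\in\cO$. The square $\varrho$ of a real normalized eigenfunction satisfies
\[
\beta^2\varrho'''=4(Z^2-\beta n)\varrho'+4Z\varrho .
\]
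Multiplying by $Z^{2l+1}$ and integrating by parts, we find that $\int Z^{2l}\varrho\,dZ=\beta^l\mu_l(n)$, where $\mu_0=1$ and
\begin{equation}\label{rec}
(2l+2)\mu_{l+1}=(2l+1)n\mu_l+\tfrac12l(4l^2-1)\mu_{l-1},\qquad l\ge0 .
\end{equation}
Thus $\mu_l\in\bq[n]$ has degree exactly $l$ and the parity of $l$. In particular, the $\mu_l$ with even $l$ form a basis of $\bq[n^2]$.

Let $F$, $m$, $L$ and $d=2m$ be as in Theorem~\ref{crit}. Define
\[
k_j(n)=(n_{2j}^2-n_{2j-1}^2)/8,\qquad j=1,\dots,m .
\]
The numbers $(n^2-1)/8$, $n\in\cO$, are the triangular numbers, and every integer is a difference of two of them. So $k(n)$ maps $\cO^d$ onto $\bz^m$. There are unique polynomials $c_\alpha(r)$ such that
\begin{equation}\label{calpha}
F(k(n),r)=\sum_\alpha c_\alpha(r)\,\mu_{\alpha_1}(n_1)\cdots\mu_{\alpha_d}(n_d),
\end{equation}
where the sum is over $\alpha=(\alpha_1,\dots,\alpha_d)$ with even components and $|\alpha|\le L$. They depend linearly on $F$, with rational coefficients.

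Let $\pi_1,\dots,\pi_d$ be the first $d$ primes, and put
\begin{equation}
\theta=s_1^4,\qquad\delta=s_2^2,\qquad\ve=\theta\delta^2,\qquad
\omega_0=1,\qquad\omega_j=\theta\sqrt{\pi_j}\quad(1\le j\le d).
\end{equation}
When $\ve\ne0$ we use the scaled variables
\begin{equation}
Z_j=\omega_jy_j/\ve,\qquad S_j=Z_j^2/\omega_j,\qquad 0\le j\le d,
\end{equation}
and we write $S^\alpha=S_1^{\alpha_1}\cdots S_d^{\alpha_d}$. With $N_L=(4L^3)^L$ we define
\begin{equation}\label{qdef}
q_0=\sum_{j=1}^d(N_L+S_j^L),\qquad q_1=\sum_\alpha c_\alpha(r)S^\alpha,\qquad
q=(1+2S_0)q_0+\theta^{1/2}q_1 .
\end{equation}
Finally, we put
\begin{equation}\label{Vdef}
\begin{gathered}
v_0=|Z|^2-1,\qquad g=\ve(\theta^Lq+\delta),\qquad G=1-tg+g^2,\\
v=Gv_0,\qquad V=\ve^{4L+6}v .
\end{gathered}
\end{equation}

The function $v$ is a polynomial in $t$, $r$, $s$, the $Z_j^2=\omega_j^2y_j^2/\ve^2$ and the $S_j^2=\omega_j^2y_j^4/\ve^4$, and its degree in $y$ is $4L+6$. Since $\omega_j^2\in\bz[s]$, we find that $V$ is a polynomial in $(t,y,r,s)$. Its coefficients are polynomials over $\bq$ in those of $F$.

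In what follows we assume that $|r|\le1$, that $\ve\ne0$, and that $|t|$, $\theta$ and $\delta$ are sufficiently small. In Sects.~\ref{pot}--\ref{est} the constants depend only on $F$ and $L$. Observe that $\theta^Lq$ is a polynomial in $Z$ with uniformly bounded coefficients, which is even in each variable. Let $\Eu=Z\cdot\partial_Z=y\cdot\partial_y$.

\begin{lem}\label{vlem}
We have $g>0$, $G\ge3/4$ and
\begin{equation}\label{vest}
v\ge\tfrac34|Z|^2-2,\qquad|\partial_tv|\le v+4,\qquad|\partial_tv|\le4(\Eu v-v).
\end{equation}
The polynomial $V$ is admissible.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{dom}
0\le S^\alpha\le q_0\qquad\text{when }|\alpha|\le L ,
\end{equation}
so $|q_1|+|\Eu q_1|\le Cq_0$. The polynomial $(1+2S_0)q_0$ has nonnegative coefficients in $S$. For small $\theta$ we therefore get $q\ge(1+2S_0)q_0/2$, $g>0$ and
\[
-g/4\le\Eu g\le Cg .
\]
For $|t|\le1$ we have $G\ge\max(3/4,g)$, and $G$ decreases in $t$. This gives the admissibility for $\ve\ne0$, and for $\ve=0$ by continuity.

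When $|Z|\le1$ we have $g=O(\ve)$, so $G\le2$. This gives the first inequality in \eqref{vest}. The second follows since $|\partial_tv|=g|v_0|\le|v|$ and $v\ge-2$. For the third we write
\[
\Eu v-v=G(|Z|^2+1)+(|Z|^2-1)\Eu G,\qquad\Eu G=(2g-t)\Eu g .
\]
For $|Z|\ge1$ and small $|t|$ we have $\Eu G\ge-g^2/2-C|t|g\ge-3G/4$. For $|Z|\le1$ we have $|\Eu G|\le C\ve\le3G/4$. In both cases $\Eu v-v\ge G(|Z|^2+1)/4\ge|\partial_tv|/4$.
\end{proof}

\section{The level crossings}\label{cross}

For $\hbar>0$ we put
\begin{equation}
K=-\sum_{j=0}^d\hbar^2\omega_j^2\partial_{Z_j}^2 .
\end{equation}
The operator $K+|Z|^2$ has an orthonormal basis of real product eigenfunctions $\psi_n$, $n=(n_0,\dots,n_d)\in\cO^{d+1}$, with the eigenvalues
\[
e=\hbar\,\omega\cdot n=\sum_j\omega_je_j,\qquad e_j=\hbar n_j .
\]
We write $\w f=\int f\psi_n^2\,dZ$. The variables $S_j$ are independent with respect to this mean, and $\w{S_j^l}=\hbar^l\mu_l(n_j)$. From \eqref{rec} we obtain $\w{S_j}=e_j/2$ and
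\begin{equation}\label{hyper}
\w{S_j^l(e_j-S_j)}=\frac{e_j\w{S_j^l}-\tfrac12l(4l^2-1)\hbar^2\w{S_j^{l-1}}}{2l+2}.
\end{equation}

Since $\partial_tv=-gv_0$, the direction in which the level $n$ moves is governed by $\w{-qv_0}$.

\begin{prop}\label{crossprop}
Let $|r|\le1$.
\begin{enumerate}
\item[(a)] Assume that $F(k,r)\ge0$ for all $k\in\bz^m$. If $\theta$ is smaller than a constant independent of $r$, then $\w{-qv_0}\ge0$ for all $n$ and $\hbar$ such that $e\le1$.
\item[(b)] Assume that $F(k,r)<0$ for some $k\in\bz^m$. Then there is an $n$ with $n_0=1$ such that $\w{-qv_0}<0$ when $e=1$, for all sufficiently small $\theta>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e\le1$. Then $\hbar\le e_0\le1$ and $\hbar^2\le e_j$ for every $j$. We shall use that
\begin{equation}\label{split}
\begin{gathered}
-v_0=(e_0-S_0)+Y,\qquad Y=\sum_{j\ge1}\omega_j(e_j-S_j)+(1-e),\\
\sum_{j\ge1}\omega_je_j+(1-e)=1-e_0 .
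\end{gathered}
\end{equation}

First we consider the term $(1+2S_0)q_0$ in \eqref{qdef}. By \eqref{hyper},
\begin{equation}\label{fast}
\w{(1+2S_0)(e_0-S_0)}=\tfrac12e_0(1-e_0)+\tfrac34(e_0^2-\hbar^2).
\end{equation}
For $S\ge0$ we have $2L^3S^{L-1}\le(S^L+N_L)/2$, as one sees by considering $S\ge4L^3$ and $S\le4L^3$ separately. So \eqref{hyper} gives $\w{S_j^L(e_j-S_j)}\ge e_j(\w{S_j^L}-N_L)/(4L+4)$. Since $\w{e_j-S_j}=e_j/2$, we obtain
\[
\w{q_0(e_j-S_j)}\ge e_j\w{q_0}/(4L+4),\qquad j\ge1 .
\]
By \eqref{split} this gives $\w{q_0Y}\ge(1-e_0)\w{q_0}/(4L+4)$. Now $\w{1+2S_0}\ge1$ and $1-e_0\ge(1-e_0^2)/2$, so we find from \eqref{fast} that
\begin{equation}\label{main}
\w{-(1+2S_0)q_0v_0}\ge\Bigl(\tfrac34(e_0^2-\hbar^2)+\frac{1-e_0}{4L+4}\Bigr)\w{q_0}\ge\frac{1-\hbar}{8L+8}\,\w{q_0}.
\end{equation}

Next we consider $q_1$. By \eqref{hyper} and \eqref{dom} we have $|\w{S^\alpha(e_j-S_j)}|\le Ce_j\w{q_0}$ when $|\alpha|\le L$ and $j\ge1$. Thus \eqref{split} gives
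\begin{equation}\label{dio}
\w{-q_1v_0}=\tfrac12e_0\w{q_1}+O\bigl((1-\hbar)\w{q_0}\bigr).
\end{equation}
By \eqref{calpha} we have $F(k(n),r)=\sum c_\alpha(r)\hbar^{-|\alpha|}\w{S^\alpha}$. It follows that
\begin{equation}\label{dio2}
\w{q_1}=F(k(n),r)+O\bigl((1-\hbar)\w{q_0}\bigr)\qquad\text{when }\hbar\ge1/2 .
\end{equation}
When $\hbar\le1/2$ we simply have $|\w{q_1}|\le C\w{q_0}\le2C(1-\hbar)\w{q_0}$.

In case (a) we therefore get $\w{-q_1v_0}\ge-C(1-\hbar)\w{q_0}$. This term is multiplied by $\theta^{1/2}$ in \eqref{qdef}, so \eqref{main} dominates it for small $\theta$.

In case (b) we choose $n$ with $n_0=1$ and $k(n)=k$, and let $\theta\to0$ with $e=1$. Then $e_0=\hbar=1-O(\theta)$, and $\omega_j=O(\theta)$ for $j\ge1$. By \eqref{split} and \eqref{fast} the left hand side of \eqref{main} is $O(\theta)$. Thus \eqref{dio} and \eqref{dio2} give
\[
\w{-qv_0}=\tfrac12\theta^{1/2}F(k,r)+O(\theta),
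\]
which is negative for small $\theta$.
\end{proof}

\section{The a priori estimates}\label{est}

In this section we assume that (i) in Theorem~\ref{crit} holds. For fixed $(r,s)$ we consider
\begin{equation}\label{Hdef}
H=H(t)=-\Delta_y+\lambda V+E,\qquad H'=\lambda\partial_tV ,
\end{equation}
acting in the $y$ variables. Norms without index are $L^2$ norms.

\begin{prop}\label{monprop}
There are constants $c,C>0$ such that the following holds when $|t|,|r|,|s|<c$, $\ve\ne0$ and $u\in C_0^\infty(\br^{d+1})$. If $\lambda\ge0$ and $E\ge0$, then
\begin{equation}\label{mon}
(H'u,u)\ge-C\mn{Hu}\mn u .
\end{equation}
If $\lambda<0$, $E=0$ and $|y|<1/2$ in the support of $u$, then
\begin{equation}\label{mon2}
(H'u,u)\ge-\tfrac13\mn{Hu}^2-C\mn{Hu}\mn u .
\end{equation}
\end{prop}

The estimate \eqref{mon} is trivial for $\lambda=0$. For $\lambda>0$ we define $\hbar$ by $\hbar^{-2}=\lambda\ve^{4L+8}$. In the $Z$ variables we then have
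\begin{equation}\label{hdef}
H=(\ve\hbar)^{-2}h,\qquad h=K+v+E_*,\qquad E_*=(\ve\hbar)^2E\ge0 .
\end{equation}
Since $v$ is a polynomial tending to $+\infty$, the operator $h$ is essentially self-adjoint and has a discrete spectrum with eigenfunctions in the Schwartz space $\cS$. Let $\cE$ be the span of the eigenfunctions with eigenvalues $\le1$. By \eqref{vest} we have $h\ge\frac{\sqrt3}2\hbar-2+E_*$, so $\cE=0$ unless $\hbar\le4$ and $E_*\le3$. Put $\nabla_j=\hbar\omega_j\partial_{Z_j}$. The following lemma will be proved in Sect.~\ref{lempf}.

\begin{lem}\label{momlem}
For all multi-indices $\alpha,\beta$ we have $\mn{Z^\alpha\nabla^\beta u}\le C_{\alpha\beta}\mn u$ when $u\in\cE$, uniformly in $t$, $r$, $s$, $\hbar$ and $E_*$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{monprop}]
For $\lambda>0$ it suffices to prove \eqref{mon} with $H$ replaced by $h$, since the estimate is homogeneous. We have
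\[
h'=\partial_tv=\ve W,\qquad W=-(\theta^Lq+\delta)v_0 ,
\]
where $W$ is a polynomial in $Z$ of degree $2L+4$ with bounded coefficients.

\emph{Step 1: reduction to $\cE$.} Write $u=u_1+u_2$ with $u_1\in\cE$ and $u_2\perp\cE$. Since $h\ge1$ on $\cE^\perp$, we find from \eqref{vest} that
\[
|(h'u_2,u_2)|\le((h+4)u_2,u_2)\le5\mn{hu}\mn u .
\]
We have $\mn{u_2}\le\mn{hu}$, so Lemma~\ref{momlem} gives $|(h'u_1,u_2)|\le C\mn{hu}\mn u$. Thus we may assume that $u\in\cE$, $\hbar\le4$ and $E_*\le3$. We shall prove two lower bounds for $(Wu,u)$, using Lemma~\ref{momlem} throughout.

\emph{Step 2: the bound given by condition $(\Psi)$.} Put $f=(\theta^Lq+\delta)/G\ge0$, so that $W=-fv=f(K+E_*-h)$. Since $G\ge3/4$, the derivatives of $f$ have uniform polynomial bounds. Integration by parts gives
\[
\re(fKu,u)=\int f|\nabla u|^2\,dZ-\frac12\sum_j\int(\nabla_j^2f)|u|^2\,dZ .
\]
Hence there is a constant $C_1>0$ such that
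\begin{equation}\label{bounda}
(Wu,u)\ge-C_1\hbar^2\mn u^2-C\mn{hu}\mn u .
\end{equation}

\emph{Step 3: the bound given by averaging.} Let $h_0=K+v_0+E_*$. Then $h=h_0+\ve w$, where $w$ is a polynomial in $Z$ with bounded coefficients. Put $b_j=Z_j+\nabla_j$, so that
\[
Z_j=(b_j+b_j^*)/2,\qquad[h_0,b_j^*]=2\hbar\omega_jb_j^*,\qquad[h_0,b_j]=-2\hbar\omega_jb_j .
\]
Expand $W$ in the $b_j$ and $b_j^*$. Let $W_\nu$, $\nu\in\bz^{d+1}$, be the sum of the terms which for each $j$ contain $\nu_j$ more factors $b_j^*$ than factors $b_j$. Then $[h_0,W_\nu]=2\hbar(\omega\cdot\nu)W_\nu$, and $W_0\psi_n=\w W\psi_n$.

Only finitely many $\nu$ occur, and the numbers $\sqrt{\pi_j}$ are linearly independent over $\bq$. For small $\theta$ we therefore have $|\omega\cdot\nu|\ge\theta/C$ when $\nu\ne0$. With $A=\sum_{\nu\ne0}W_\nu/(2\,\omega\cdot\nu)$ we obtain
\[
W-W_0=\hbar^{-1}[h_0,A]=\hbar^{-1}[h,A]-\ve\hbar^{-1}[w,A].
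\]
Here $\theta A$ and $\theta\hbar^{-1}[w,A]$ are polynomials in $Z$ and $\nabla$ with bounded coefficients. Since $\ve/\theta=\delta^2$, it follows that
\begin{equation}\label{offdiag}
|((W-W_0)u,u)|\le C(\theta\hbar)^{-1}\mn{hu}\mn u+C\delta^2\mn u^2 .
\end{equation}

Next we estimate the eigenvalues $\w W$ of $W_0$. If $e\le1$, then $\w{-v_0}=1-e/2\ge1/2$, so Proposition~\ref{crossprop}(a) gives $\w W\ge\delta/2$. If $e>1$, then we compare with the same state $n$ for the parameter $\hbar/e$. This has energy $1$, and its moments are uniformly bounded. Passing from $\hbar/e$ to $\hbar$ multiplies the moments of degree $2l$ by $e^l$. Thus in both cases
\[
\w W\ge\delta/2-C(e-1)_+(1+e)^{L+1}.
\]
The eigenvalue of $h_0$ on $\psi_n$ is $e-1+E_*$, and $(e-1)_+\le|e-1+E_*|$. By the Cauchy--Schwarz inequality we obtain
\[
(W_0u,u)\ge\tfrac12\delta\mn u^2-C\mn{h_0u}\,\mn{(K+|Z|^2+1)^{L+1}u}.
\]
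Now $\mn{h_0u}\le\mn{hu}+C\ve\mn u$. Together with \eqref{offdiag} this gives, for small $\delta$,
\begin{equation}\label{boundb}
(Wu,u)\ge\tfrac14\delta\mn u^2-C(\theta\hbar)^{-1}\mn{hu}\mn u .
\end{equation}

\emph{Step 4: combining the bounds.} Multiply \eqref{bounda} by $\delta/4$ and \eqref{boundb} by $C_1\hbar^2$, and add. The terms with $\mn u^2$ cancel. Since $\delta/4+C_1\hbar^2\ge\hbar(C_1\delta)^{1/2}$, we find
\[
(Wu,u)\ge-C\theta^{-1}\delta^{-1/2}\mn{hu}\mn u .
\]
Multiplication by $\ve=\theta\delta^2$ gives \eqref{mon}.

\emph{Step 5: the case $\lambda<0$.} We return to the $y$ variables. The operator $\Eu+(d+1)/2$ is antisymmetric, which gives the virial identity
\[
\re\bigl(Hu,(2\Eu+d+2)u\bigr)=3\mn{\partial_yu}^2+|\lambda|\bigl((\Eu V-V)u,u\bigr).
\]
Since $|y|<1/2$ in the support, the left hand side is at most
\[
\mn{Hu}\mn{\partial_yu}+(d+2)\mn{Hu}\mn u\le3\mn{\partial_yu}^2+\tfrac1{12}\mn{Hu}^2+(d+2)\mn{Hu}\mn u .
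\]
By \eqref{vest} we have $|H'|\le4|\lambda|(\Eu V-V)$, and \eqref{mon2} follows.
\end{proof}

\begin{prop}\label{estprop}
If \textup{(i)} holds, then the origin has a neighborhood $\Omega$ such that
\begin{equation}\label{L2}
\mn u\le C\mn{P_j^*u},\qquad u\in C_0^\infty(\Omega),\quad j=1,2,3 .
\end{equation}
\end{prop}

\begin{proof}
Take the Fourier transform in $x$ and $z$, and fix $(\xi,\zeta,r,s)$ with $\xi\ne0$ and $\ve\ne0$. This only excludes a set of measure zero. With the notation \eqref{kle} and \eqref{Hdef}, the operator $P_j^*$ becomes $-\partial_t+\kappa H$, multiplied by $\xi^{2M}$ when $j=3$. In $L^2(dt\,dy)$ we have
\[
\mn{(-\partial_t+\kappa H)u}^2=\mn{\partial_tu}^2+\kappa^2\mn{Hu}^2+\kappa(H'u,u).
\]
The case $\lambda<0$ only occurs when $\kappa=1$ and $E=0$. So Proposition~\ref{monprop} shows that the right hand side is at least $\mn{\partial_tu}^2-C^2\mn u^2$, with $C$ independent of the parameters. This is at least $\mn u^2$ if $|t|$ is small enough in $\Omega$.

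By integrating over the parameters we obtain \eqref{L2} for $j=1,2$. For $j=3$ we obtain $\mn{D_x^{2M}u}\le\mn{P_3^*u}$, which gives \eqref{L2} since $x$ is bounded in $\Omega$.
\end{proof}

\section{The pseudomodes}\label{modes}

\begin{prop}\label{nonsolv}
If \textup{(i)} in Theorem~\ref{crit} fails, then $P_j$ is not microlocally solvable at $\Gamma$, $j=1,2,3$.
\end{prop}

\begin{proof}
Assume that \eqref{solvest} holds for $P=P_j$. For $j=1,2$ the variables $z$, $\zeta$ and $a_5$ below are to be omitted.

\emph{Step 1: the choice of a level.} There are arbitrarily small $r_0$ such that $F(k,r_0)<0$ for some $k\in\bz^m$. Fix such an $r_0$, and take $n$ from Proposition~\ref{crossprop}(b). Then fix a small $\vartheta>0$, and put $\theta=\vartheta^4$ and $\hbar=1/(\omega\cdot n)$. We make these choices so that
\begin{equation}\label{bdef}
b=\hbar^{-2}\theta^L\w{qv_0}>0,\qquad\omega\cdot n<3 .
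\end{equation}
Let $X_0$ be the point where $r=r_0$, $s=(\vartheta,0)$ and the other variables vanish. We may also assume that $X_0\in\Omega$, and that the ray $\Gamma_0$ over $X_0$ with the direction of $\Gamma$ does not meet $\wf(B)$.

If $\omega\cdot n^*=\omega\cdot n$ with $n^*\in\cO^{d+1}$, then $n_0^*=1$ by \eqref{bdef}. This gives $n^*=n$ by the linear independence of the $\sqrt{\pi_j}$. Thus $0$ is a simple eigenvalue of
\[
\cL_0=-\Delta_Y+\hbar^{-2}v_0 ,
\]
where $v_0$ is evaluated at $Z_j=\omega_jY_j$. Let $\psi(Y)$ be a real normalized eigenfunction, and $\Pi$ the orthogonal projection on $\psi$.

\emph{Step 2: the scaling.} Let $\sigma\to0+$. Put $\kappa_\sigma=1$ for $j=1,2$ and $\kappa_\sigma=\sigma^2$ for $j=3$, and
\[
\ve_\sigma=\vartheta^4\sigma^4,\qquad\gamma=\ve_\sigma^{3/2}\kappa_\sigma^{-1/2}.
\]
Thus $\gamma$ is $\vartheta^6\sigma^6$ or $\vartheta^6\sigma^5$. Let $\xi_\sigma$ be the positive value of $\xi$ for which $\lambda\ve_\sigma^{4L+8}=\hbar^{-2}$. For $a\in\br^5$ with $|a|\le1$ we substitute
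\begin{equation}\label{subst}
\begin{gathered}
t=(\ve_\sigma/\kappa_\sigma)^{1/2}T,\qquad y=\ve_\sigma Y,\qquad r=r_0+\gamma a_1,\qquad s_1=\vartheta+\gamma a_2,\\
s_2=\sigma(1+\gamma a_3),\qquad\xi=\xi_\sigma(1+\gamma a_4),\qquad\zeta=\sigma\xi_\sigma(1+\gamma a_5).
\end{gathered}
\end{equation}

The quantities $\ve/\ve_\sigma$, $\kappa/\kappa_\sigma$ and $\lambda\ve_\sigma^{4L+8}\hbar^2$ are smooth functions of $\gamma a$ which are equal to $1$ at $0$. As polynomials in $(T,Y)$ we have
\[
tg=\gamma T\bigl(\theta^Lq+O(\sigma)\bigr),\qquad g^2=O(\sigma^8)=O(\gamma\sigma).
\]
For $j=3$ we also have $\ve_\sigma^2E=O(\sigma^{2M-16L-24})=O(\sigma^6)=O(\gamma\sigma)$. Consequently
\begin{equation}\label{Lexp}
\cL:=\ve_\sigma^2\kappa_\sigma^{-1}(-\partial_t+\kappa H)=\cL_0+\gamma\cL_1+\gamma\sigma\cL_2,
\end{equation}
where
\[
\cL_1=-\partial_T-\hbar^{-2}\theta^LT\,qv_0+\cL_1' .
\]
Here $q$ and $v_0$ are evaluated at $a=0$. The term $\cL_1'$ is a differential operator in $Y$ with real polynomial coefficients, which is independent of $T$ and linear in $a$. The term $\cL_2$ is a differential operator in $Y$ whose coefficients are polynomials in $(T,Y)$ of bounded degree. They are smooth in $a$, uniformly as $\sigma\to0$.

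\emph{Step 3: the transport equations.} Let $\mathcal F$ be the Fr\'echet space of smooth functions of $a$, $|a|\le1$, with values in $\cS(\br_T\times\br_Y^{d+1})$. By \eqref{bdef}, the operator $\Pi\cL_1$ acts on $\Pi\mathcal F$ as
\begin{equation}\label{annih}
-\partial_T-bT+\ell(a),
\end{equation}
where $\ell$ is real and linear. Since $b>0$, this is a translate of an annihilation operator. Its kernel contains
\[
\phi=e^{-bT^2/2+\ell(a)T}\psi(Y),
\]
and by Hermite expansions it has a continuous right inverse $R_1$ on $\Pi\mathcal F$. In the same way, there is a continuous operator $R_0$ on $\mathcal F$ such that $\cL_0R_0=1-\Pi$. Put
\[
R=\gamma^{-1}R_1\Pi+R_0(1-\cL_1R_1\Pi).
\]
Using $\cL_0\Pi=0$ and $\Pi\cL_1R_1\Pi=\Pi$, we find from \eqref{Lexp} that $\cL R=1+\sigma Q$. The operators $Q$ and $\gamma R$ are equicontinuous on $\mathcal F$ as $\sigma\to0$.

Since $\Pi\cL_1\phi=0$, the function $w_0=\phi-\gamma R_0\cL_1\phi$ satisfies $\cL w_0=O(\gamma\sigma)$. For any $N$, the function
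\[
w=w_0-R\sum_{l<N}(-\sigma Q)^l\cL w_0
\]
then satisfies
\begin{equation}\label{wsol}
w=\phi+O(\sigma),\qquad\cL w=(-\sigma Q)^N\cL w_0=O(\sigma^N)\qquad\text{in }\mathcal F .
\end{equation}

\emph{Step 4: the contradiction.} Take $0\ne\chi\in C_0^\infty(\{|a|<1\})$ and put
\begin{align*}
u_\sigma&=\iint e^{i(x\xi+z\zeta)}\chi(a)w(T,Y,a)\,da_4\,da_5\\
&=e^{i\xi_\sigma(x+\sigma z)}\,U_\sigma(T,Y,\gamma\xi_\sigma x,\gamma\sigma\xi_\sigma z,a_1,a_2,a_3).
\end{align*}
By \eqref{wsol}, $U_\sigma$ converges in $\cS$ to a nonzero limit. Since $P_j^*$ contains no derivatives in $(r,s)$, the function $P_j^*u_\sigma$ has the same form, with an amplitude which is $O(\sigma^{N-N_0})$ in $\cS$. Here $N_0$ is independent of $N$.

The factors by which the variables are magnified in $U_\sigma$ are
\[
(\kappa_\sigma/\ve_\sigma)^{1/2},\quad\ve_\sigma^{-1},\quad\gamma\xi_\sigma,\quad\gamma\sigma\xi_\sigma,\quad\gamma^{-1},\quad(\gamma\sigma)^{-1}.
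\]
Now $\xi_\sigma$ is a constant times a power of $\sigma$, and $\xi_\sigma\ge c\sigma^{-32}$. So all these factors lie between $c/\sigma$ and $C\gamma\xi_\sigma$.

The lower bound shows that we may multiply $u_\sigma$ by a fixed function in $C_0^\infty(\Omega)$ which is equal to $1$ near $X_0$. The resulting errors are $O(\sigma^\infty)$ in every Sobolev norm, while $\mn{u_\sigma}$ is comparable to a fixed power of $\sigma$. The upper bound shows that the Fourier transform of $u_\sigma$ is concentrated within the distance $\gamma^{1/2}\xi_\sigma$ from the point where $\xi=\xi_\sigma$, $\zeta=\sigma\xi_\sigma$ and the other dual variables vanish. The remainder is again $O(\sigma^\infty)$ in every Sobolev norm. Thus $u_\sigma$ concentrates at $\Gamma_0$, and
\[
\mn{u_\sigma}_{(l)}\asymp\xi_\sigma^l\mn{u_\sigma}\quad\forall\,l,\qquad
\mn{Bu_\sigma}=O(\sigma^\infty),\qquad
\mn{P_j^*u_\sigma}_{(\nu)}\le C\sigma^{N-N_0}\xi_\sigma^{\nu}\mn{u_\sigma}.
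\]
If $N$ is large enough, this contradicts \eqref{solvest} when $\sigma\to0$.
\end{proof}

\begin{rem}\label{smallrem}
The same proof applies to Example~\ref{exsmall}. There $d=0$, $\hbar=1$, $g=\ve Z^2$ and $b=1/4$. One takes $s=\sigma(1+\gamma a_3)$, $\ve_\sigma=\sigma^2$, $\gamma=\sigma^3$ and $\xi_\sigma=\sigma^{-12}$. We still have $g^2=O(\gamma\sigma)$, and the magnification factors lie between $1/\sigma$ and $\gamma\xi_\sigma$.
\end{rem}

\section{Proof of Lemma \ref{momlem}}\label{lempf}

We may assume that $\hbar\le4$, $E_*\le3$ and $\omega_j\le1$. The space $\cE\subset\cS$ is finite dimensional and invariant under $h$, and $\mn{hu}\le2\mn u$ on $\cE$ since $h\ge-2$. Let $\varrho=(1+|Z|^2)^{1/2}$, and let $m_l$ be the supremum of $\mn{\varrho^lu}$ over the unit ball of $\cE$. Then $m_l$ is finite and $m_0\le1$. Integration by parts gives
\[
\re(\varrho^lhu,\varrho^lu)=\mn{\nabla(\varrho^lu)}^2+((v+E_*)\varrho^lu,\varrho^lu)-\mn{(\nabla\varrho^l)u}^2 .
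\]
We have $|\nabla\varrho^l|\le4l\varrho^l$, and $v\ge\frac34\varrho^2-3$ by \eqref{vest}. For $u$ in the unit ball of $\cE$ we obtain
\[
\mn{\nabla(\varrho^lu)}^2+\tfrac34\mn{\varrho^{l+1}u}^2\le(5+16l^2)m_l^2 .
\]
By induction on $l$, this proves the lemma for $|\beta|\le1$ and all $\alpha$.

Assume that the lemma holds for $|\beta|\le l$ and all $\alpha$, where $l\ge1$. We have
\[
K(Z^\alpha u)=Z^\alpha hu-Z^\alpha(v+E_*)u+[K,Z^\alpha]u .
\]
This is a sum of terms $Z^{\alpha'}\nabla^{\beta'}u'$ with bounded coefficients, where $|\beta'|\le1$ and $u'$ is $u$ or $hu\in\cE$. If $|\beta|=l+1$, then Plancherel's formula and the induction hypothesis give
\[
\mn{\nabla^\beta(Z^\alpha u)}\le\sum_{|\beta'|=l-1}\mn{\nabla^{\beta'}K(Z^\alpha u)}\le C\mn u .
\]
Commuting $\nabla^\beta$ with $Z^\alpha$ only gives terms of lower order, which completes the induction.\qed

\section{The proofs of Theorems \ref{crit} and \ref{mainthm}}\label{pf}

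\begin{proof}[Proof of Theorem~\ref{crit}]
The statements about $V$ were proved in Sect.~\ref{pot}. By Proposition~\ref{estprop} and the Hahn--Banach theorem, (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (iv) as noted in Sect.~\ref{state}. By Proposition~\ref{nonsolv}, (iv) implies (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $A$ be given by \eqref{sigma2}. The set
\[
A'=\{(a,b)\in\bn^2:\ \forall\,k\le b\ \ \exists\,l\ \ \text{$R(a,k,l)$ is false}\}
\]
is recursively enumerable. If $a\in A$, then $(a,b)\in A'$ for only finitely many $b$. If $a\notin A$, then $(a,b)\in A'$ for all $b$.

By the theorem of Matiyasevich, Robinson, Davis and Putnam, every recursively enumerable set is Diophantine, see \cite{Ma} and \cite{DMR}. After writing the natural unknowns as sums of four squares, we obtain an integer $m$ and a polynomial $f$ with integer coefficients such that for $a,b\in\bn$
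\[
(a,b)\in A'\iff\exists\,k'\in\bz^{m-1}\ \ f(a,b,k')=0 .
\]
For $k=(k_1,k')$ we put
\[
F_a(k,r)=2f(a,k_1^2,k')^2+2(rk_1^2-1)^2-1 .
\]
Let $a\in\bn$ and $k\in\bz^m$. Then $F_a(k,r)\ge1$ unless $f(a,k_1^2,k')=0$.

If $a\in A$, then $k_1$ is bounded on the integer zeros of $f(a,k_1^2,k')$. For small $|r|$ we thus have $|rk_1^2|\le1/4$ at these zeros, so that $F_a(k,r)>0$ there too. Hence (i) holds. If $a\notin A$, then for every $k_1\ge1$ there is a $k'$ with $F_a(k,k_1^{-2})=-1$, so (i) fails. We can choose $L$ independently of $a$, and then Theorem~\ref{crit} gives a polynomial $V_a$ with the required properties.

It remains to prove the converse statement. Let $P$ be an operator of order $\mu$ in $n$ variables $X$, with polynomial coefficients over $\bq(i)$. Put $\Omega_\nu=(-1/\nu,1/\nu)^n$, and let $\mn u_\nu^2=\sum_{|\alpha|\le\nu}\mn{\partial^\alpha u}^2$. Then $P$ is locally solvable at the origin if and only if there is an integer $\nu\ge1$ such that
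\begin{equation}\label{hineq}
|(f,u)|^2\le\nu\mn f_\nu^2\mn{P^*u}_\nu^2,\qquad f,u\in C_0^\infty(\Omega_\nu).
\end{equation}
In fact, the necessity follows from \cite[Lemma~6.1.2]{Ho63} and Sobolev's inequality, and the sufficiency from the Hahn--Banach theorem.

Consider the products of $\prod_j(\nu^{-2}-X_j^2)^{\nu+\mu+1}$ with polynomials over $\bq(i)$. They form a dense subset of the closure of $C_0^\infty(\Omega_\nu)$ in the norm $\mn\cdot_{\nu+\mu}$. So \eqref{hineq} holds if and only if it holds for all $f$ and $u$ of this form. For such functions both sides are rational numbers that can be computed exactly. Thus local solvability has the form \eqref{sigma2}, which completes the proof.
\end{proof}

\end{document}
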